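\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Law}{Law}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fg}{\mathfrak{g}}
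\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fvx}{\mathfrak{v}^{\times}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Expanding measures: A short proof of rigidity]{Expanding measures: A short proof of measure rigidity on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a real Lie group, $\Lambda<G$ a discrete subgroup and $\mu$ an $H$-expanding measure with finite first moment on a semisimple subgroup $H$ of $G$. Prohaska--Sert--Shi deduced from the work of Eskin--Lindenstrauss that ergodic $\mu$-stationary probability measures on $G/\Lambda$ are invariant and homogeneous. We give a short proof of this theorem which uses neither the classification of Eskin--Lindenstrauss nor that of Benoist--Quint. Invariance under unipotent elements is read off from the symmetry of an infinite stationary measure on pairs of points. Apart from textbook ergodic theory, we rely only on the theorems of Ratner and Mozes--Shah on unipotent flows.
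\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec;intro}

Ratner's theorem~\cite{ratner} describes the probability measures on a homogeneous space $X=G/\Lambda$ that are invariant under a unipotent flow. For groups without unipotent elements, the corresponding problem is to describe the stationary measures of a random walk. It was solved for large groups of toral automorphisms by Bourgain--Furman--Lindenstrauss--Mozes~\cite{bflm}, and for compactly supported walks that are Zariski dense in a semisimple group without compact factors by Benoist--Quint~\cite{bq1,bq2}, who introduced the exponential drift argument. Simmons--Weiss~\cite{sw} treated certain walks on parabolic subgroups. Building on Eskin--Mirzakhani~\cite{em}, Eskin--Lindenstrauss~\cite{el} replaced Zariski density by an expansion hypothesis. From their result, Prohaska--Sert--Shi~\cite{pss} derived a rigidity theorem for the class of $H$-expanding measures. The purpose of this article is to prove that theorem directly.

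Let $H$ be a connected semisimple Lie group without compact factors and with finite center. Let $\mu$ be a probability measure on $H$, and $\Gamma_\mu$ the closed subgroup generated by its support. Throughout, $h=(h_1,h_2,\dots)$ is a sequence of independent random elements of law $\mu$, and
\[
\beta_t=h_t\dotsm h_1,\qquad \beta_0=e.
\]
The measure $\mu$ is \emph{$H$-expanding} if, in each finite-dimensional real representation of $H$ with no nonzero fixed vector, each $v\ne0$ satisfies
\[
\liminf_{t\to\infty}\frac1t\log\abs{\beta_tv}>0\quad\text{almost surely.}
\]
It has a \emph{finite first moment} if $\log\max(\norm{g},\norm{g^{-1}})$ is $\mu$-integrable in a representation with finite kernel. This function is then integrable in every representation (see \cite[Lemmas~10.6,~10.7]{bqbook}). A measure $\nu$ is \emph{stationary} if $\mu*\nu=\nu$, and a stationary probability measure is \emph{ergodic} if it is extremal among these. A probability measure $\nu$ on $X$ is \emph{homogeneous} if it is carried by a single orbit of its stabilizer $\Stab_G(\nu)$.

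\subsection{Measure rigidity}
The following is the main theorem of~\cite{pss}.

\begin{thm}[{\cite[Theorem~1.1]{pss}}]\label{thm;rigidity}
Let $G$ be a real Lie group, $\Lambda<G$ a discrete subgroup, and $H\leqslant G$ a connected semisimple subgroup without compact factors and with finite center. Suppose that $\mu$ is an $H$-expanding probability measure on $H$ with finite first moment, and that $\nu$ is an ergodic $\mu$-stationary probability measure on $G/\Lambda$. Then $\nu$ is $\Gamma_\mu$-invariant and homogeneous, and $H$ normalizes $\Stab_G(\nu)^\circ$.
\end{thm}

The proof in~\cite{pss} applies \cite[Theorem~1.7]{el} repeatedly. Almost all of the difficulty lies in that result, whose proof takes about a hundred pages. It involves inert subspaces, bounded subspaces and synchronized exponents of cocycles, leafwise measures, and a separate analysis of a degenerate case. A different route, through projection theorems, was found by B\'enard--He~\cite{bh}. It gives effective results, but requires $G$ to be simple, $\Lambda$ to be a lattice, and $\mu$ to be Zariski dense with an exponential moment. The method of~\cite{em,el} has been extended to smooth dynamics in~\cite{befr}.

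\subsection{Unipotent invariance}
For the sake of an induction, we let $H$ act on $X$ through an arbitrary continuous homomorphism $H\to G$. Denote by $L$ the identity component of the centralizer of its image. Most of the article is spent on the next statement.

\begin{thm}\label{thm;unipotent}
Let $G$ be connected, let $\mu$ be $H$-expanding with finite first moment, and let $\nu$ be an ergodic stationary probability measure on $X=G/\Lambda$ for which all $L$-orbits are null. Then $\nu$ is an integral of probability measures, a positive proportion of which are each invariant under some non-trivial $\Ad$-unipotent one-parameter subgroup of $G$.
\end{thm}

The proof has four steps.
\begin{itemize}
\item The walk has positive entropy. Hence there are pairs of typical points $x$ and $\exp(w)x$ that approach each other along a given trajectory of the walk (\S\ref{sec;entropy}).
\item We follow such a pair for a long time and then switch to an independent trajectory, which drives the points apart. The occupation measures of this process yield an infinite stationary measure $M$ on triples $(b,x,v)$, consisting of a past, a point and a displacement. It is symmetric under $(b,x,v)\mapsto(b,\exp(v)x,-v)$ (\S\S\ref{sec;separation}--\ref{sec;M}).
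\item Let $F(b,x)$ be the conditional measure of $M$ on the displacements. Its small scales can be observed along either trajectory, and along the first one the two points are almost indistinguishable. This gives $F(b,x)=F(b,\exp(v)x)$ (\S\S\ref{sec;futures}--\ref{sec;proof_unip}).
\item Given this identity, the symmetry of $M$ says that the law of $x$ conditioned on $F$ is invariant under $\exp(v)$.
\end{itemize}
The two trajectories distort displacements in different ways. A soft compactness argument (Lemma~\ref{lem;approx}) takes care of this, and replaces the structure theory of cocycles in~\cite{el}. No leafwise measures, Lyapunov filtrations, local limit theorems or height functions are needed. Theorem~\ref{thm;rigidity} is deduced in \S\ref{sec;rigidity}.

\subsection{Sources of the ideas}
The plan of producing unipotent invariance by a drift and then applying Ratner's theorem is due to Benoist--Quint. Sending a stably related pair along two futures, and timing its separation by an operator norm, are ideas of Eskin--Mirzakhani and Eskin--Lindenstrauss; \cite{el} is the closest earlier work. The estimates of \S\ref{sec;renewal} are in the tradition of renewal theory~\cite{kesten}, and drift estimates under a first moment were developed in this context by B\'enard--de Saxc\'e~\cite{bs}. Passing to a subspace of least dimension with positive mass is a device of Furstenberg~\cite{furstenberg}. In \S\ref{sec;entropy} we use partitions of Ma\~n\'e~\cite{mane} and the construction of Rokhlin--Sinai~\cite{rs}, which Blanchard--Host--Ruette~\cite{bhr} used to find asymptotic pairs. Lemma~\ref{lem;centralizer} is essentially \cite[Lemma~7.6]{bq2}, and the final induction follows~\cite{el,pss}. We prove all of these ingredients in the form needed. What appears to be new is the use of $M$ and $F$ in place of leafwise measures, together with Lemma~\ref{lem;approx}.

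\subsection*{Conventions}
Lie groups are second countable. The assumptions of Theorem~\ref{thm;unipotent} are in force in \S\S\ref{sec;linear}--\ref{sec;drift}. We write $gu$ for $\Ad(g)u$ and fix an $H$-invariant decomposition $\fg=\fl\oplus\fv$, where $\fl=\Lie(L)$ is the space of $H$-fixed vectors. Then $\fv\neq0$, since $X$ is not an $L$-orbit. We put $\fvx=\fv\setminus\{0\}$ and choose a norm on $\fg$ of the form $\abs{u}=\max(\abs{u_\fl},\abs{u_\fv})$. The function
\[
\chi(g)=\log\max\bigl(\norm{\Ad g},\norm{\Ad g^{-1}}\bigr)
\]
is $\mu$-integrable, and we fix $\kappa_0>\int\chi\dd\mu$. An \emph{annulus} is a set $\{v\in\fv: r\le\abs{v}\le R\}$ with $0<r<R$, and a \emph{shell} is an annulus with $R=er$. The letter $C$ denotes constants that may change from line to line.

\section{Linear random walks}\label{sec;linear}

This section concerns only the action on $\fv$, where every nonzero vector is expanded.

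\subsection{Renewal estimates}\label{sec;renewal}
Under a first moment assumption, exponential bounds hold once we discard words with too many large letters.

\begin{lem}\label{lem;tame}
There are $c,c',C>0$ and a function $\theta\ge0$ on $H$ with $\int\theta\dd\mu<c$ such that the following holds. Call $(h_1,\dots,h_n)$ \emph{tame} if $\sum_{i\le n}\theta(h_i)\le cn$. Then for all $n\geq 0$ and $v\in\fvx$,
\[
\PP\bigl((h_1,\dots,h_n)\text{ is tame and }\abs{\beta_nv}\le e^{cn}\abs{v}\bigr)\le Ce^{-c'n}.
\]
\end{lem}

\begin{proof}
First, there is $k$ with $\min_{\abs{v}=1}\EE\log\abs{\beta_kv}>0$ (cf.~\cite{fk}). If not, choose unit vectors $v_k$ with $\EE\log\abs{\beta_kv_k}\le0$. A limit point of $\frac1k\sum_{j<k}\mu^{*j}*\delta_{[v_k]}$ is a stationary measure on the projective space of $\fv$, against which the continuous function $[v]\mapsto\int\log(\abs{gv}/\abs{v})\dd\mu(g)$ has non-positive integral. By Birkhoff's theorem this integral is the mean of $\lim\frac1t\log\abs{\beta_tv}$, which contradicts expansion.

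Put $\varphi(v)=\frac1k\sum_{j<k}\EE\log\abs{\beta_jv}$. There are $C_1,c>0$ such that for all $v\in\fvx$,
\[
\bigl|\varphi(v)-\log\abs{v}\bigr|\le C_1,\qquad
\int\varphi(gv)\dd\mu(g)-\varphi(v)=\frac1k\EE\log\frac{\abs{\beta_kv}}{\abs{v}}\ge5c.
\]
The increments $\Delta_i=\varphi(\beta_iv)-\varphi(\beta_{i-1}v)$ satisfy $\abs{\Delta_i}\le\chi(h_i)+2C_1$. Let $\theta=(\chi+2C_1)\one_{\chi>R}$, with $R$ so large that $\int\theta\dd\mu<c$. The variables $\Delta_i\one_{\chi(h_i)\le R}$ are uniformly bounded and have conditional mean at least $4c$. By Azuma's inequality, the first $n$ of them sum to at least $3cn$ outside an event of probability $e^{-c'n}$. For a tame word we then get $\log(\abs{\beta_nv}/\abs{v})\ge2cn-2C_1$, which exceeds $cn$ once $n>2C_1/c$.
\end{proof}

We keep these constants $c$ and $c'$ from now on.

\begin{lem}\label{lem;renewal}
The following hold uniformly in $v\in\fvx$.
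\begin{enumerate}
\item For each $\eps>0$ there is $\delta>0$ with
$\PP\bigl(\abs{\beta_tv}\ge\delta e^{ct}\abs{v}\text{ for all }t\ge0\bigr)\ge1-\eps$.
\item There is $C$ such that $\sum_{t\geq0}\PP(\beta_tv\in A)\le C$ for all shells $A$.
\item For an annulus $A$, the quantity
\[
\eps_A(r,k)=\sup_{\abs{v}\ge r}\sum_{t\ge k}\PP(\beta_tv\in A)
\]
tends to $0$ as $k\to\infty$ with $r>0$ fixed, and as $r\to\infty$ with $k=0$.
\item If $\abs{v}\le1$ and $\tau$ is the first time with $\abs{\beta_\tau v}>1$, then $\PP(\abs{\beta_\tau v}>R)\to0$ as $R\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
By the law of large numbers, with probability close to $1$ the word $(h_1,\dots,h_t)$ is tame for all $t\ge n_0$, provided $n_0$ is large. Summing Lemma~\ref{lem;tame} over $t\ge n_0$, and using $\abs{\beta_tv}\ge\abs{v}\prod_{i\le t}e^{-\chi(h_i)}$ for $t<n_0$, we obtain (i).

By (i) there is $n_1$ such that a walk started in any shell has, with probability at least $1/2$, left it for good by time $n_1$. By the strong Markov property, the number of visits to a shell exceeds $jn_1$ with probability at most $2^{-j}$. This gives (ii).

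By (ii), the sum in (iii) is at most a constant times the probability of visiting $A$ at some time $t\ge k$. So (iii) follows from (i). For (iv), distinguish the shell containing $\beta_{\tau-1}v$. By (ii), the probability is at most $C\sum_{j\ge0}\mu(\chi>j+\log R)$.
\end{proof}

\subsection{A uniform approximation lemma}
The point of the next lemma is the uniformity in the linear map $S$. Functions in $C_c(\fvx)$ are extended by $0$ at the origin.

\begin{lem}\label{lem;approx}
Let $\rho$ be a finite measure on $\fvx$ and $\psi\in C_c(\fvx)$. Let $q_\ell$ be seminorms on $L^1(\rho)$ such that $q_\ell(f)\le2\norm{f}_1$ and $q_\ell(f)\to0$ as $\ell\to\infty$, for every $f$. Then
\[
e_\ell\coloneqq\sup_{S\in\GL(\fv)}\EE\sum_{t\ge0}q_\ell(\psi\circ\beta_tS)\longrightarrow0.
\]
Moreover, $e_\ell\le C_\psi\,\rho(\fvx)$ with $C_\psi$ independent of $\rho$ and $q_\ell$.
\end{lem}

\begin{proof}
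Let $A$ be an annulus containing $\supp\psi$. For a Borel set $E$, define $e_\ell(E)$ in the same way with $\one_E\cdot(\psi\circ\beta_tS)$ in place of $\psi\circ\beta_tS$. This is subadditive in $E$, and $e_\ell(E)\le C_\psi\rho(E)$ by Lemma~\ref{lem;renewal}(ii). In particular the last assertion holds.

Any set of positive measure contains a bounded set $E$ of positive measure lying in a subspace $W$ all of whose proper subspaces are $\rho|_E$-null: intersect it with a large ball and with a subspace of least dimension that it meets in positive measure. By exhaustion, countably many disjoint sets of this kind cover $\fvx$ up to a null set. It is therefore enough to prove $e_\ell(E)\to0$ for one of them.

Fix $\eps>0$. The kernel of a nonzero linear map $S'\colon W\to\fv$ is $\rho|_E$-null. By compactness of the set of such maps of norm $1$, there is $\delta>0$ with
\begin{equation}\label{eq;nondeg}
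\rho\bigl(\{u\in E:\abs{S'u}<\delta\norm{S'}\}\bigr)\le\eps\qquad\text{for all }S'\colon W\to\fv.
\end{equation}
Choose $R$ with $\eps_A(\delta R,0)\le\eps$. Given $S$, let $S_t=\beta_tS|_W$ and let $\tau$ be the first time with $\norm{S_\tau}>R$.

\textsc{Times $t\ge\tau$.} Condition on $h_1,\dots,h_\tau$. By \eqref{eq;nondeg} we have $\abs{S_\tau u}\ge\delta R$ for all $u\in E$ outside a set of measure $\eps$. For these $u$, the expected number of $t\ge\tau$ with $S_tu\in A$ is at most $\eps$. For the others it is bounded, by Lemma~\ref{lem;renewal}(ii). So these times contribute at most $C\eps$, with $C$ depending only on $\psi$ and $\rho(E)$.

\textsc{Times $t<\tau$.} As $E$ is bounded, $\psi\circ S_t$ vanishes on $E$ unless $\norm{S_t}\ge r$, for some $r=r(E,A)>0$. If $r\le\norm{S_t}\le R$, then $S_t$ sends some vector of a fixed basis of $W$ into a fixed annulus. By Lemma~\ref{lem;renewal}(ii), the expected number of such $t$ is bounded independently of $S$. The functions $\one_E\cdot(\psi\circ S')$ with $\norm{S'}\le R$ form a compact subset of $L^1(\rho)$, on which $q_\ell\to0$ uniformly. So the contribution of these times tends to $0$ uniformly in $S$.

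Hence $\limsup_\ell e_\ell(E)\le C\eps$.
\end{proof}

\section{Positive entropy and asymptotic pairs}\label{sec;entropy}

We now construct the pairs of points to which the drift will be applied, beginning with the standard setup (see \cite[\S2]{bqbook}).

Let $B=H^\N$ be the space of pasts, and write $gb=(g,b_1,b_2,\dots)$. For $\mu^\N$-a.e.\ $b$, the measures $(b_1\dotsm b_n)_*\nu$ converge weakly to a probability measure $\nu_b$. One has $\nu_{gb}=g_*\nu_b$ almost surely and $\int\nu_b\dd\mu^\N(b)=\nu$. Thus
\[
m=\int\delta_b\otimes\nu_b\dd\mu^\N(b)\qquad\text{on}\quad Z=B\times X
\]
is stationary for the maps $g(b,x)=(gb,gx)$.

Let $\Omega=H^\Z$, with shift $\sigma$. For $\omega=(g_j)_{j\in\Z}$ put $b=(g_{-1},g_{-2},\dots)$ and $\alpha_n=g_{n-1}\dotsm g_0$. On $\hat Z=\Omega\times X$, the map $T(\omega,x)=(\sigma\omega,g_0x)$ is invertible, and it preserves the ergodic measure $\hat m=\int\delta_\omega\otimes\nu_b\dd\mu^\Z(\omega)$. For $z=(\omega,x)$, the point $z^-=(b,x)\in Z$ has law $m$ and is independent of $(g_j)_{j\ge0}$, and $(Tz)^-=g_0z^-$. Let $\cF$ be the $T$-invariant $\sigma$-algebra generated by $\omega$.

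For $z$ in $Z$ or $\hat Z$, the notation $\exp(w)z$ means that $\exp(w)$ acts on the $X$-coordinate only. We set
\[
\iota(z,w)=(\exp(w)z,-w).
\]

\begin{prop}\label{prop;pairs}
There are a $\sigma$-algebra $\cA$ on $\hat Z$ and a probability measure $J$ on $\hat Z\times\fv$ with the following properties.
\begin{enumerate}
\item We have $\cF\subset T^{-1}\cA\subset\cA$, and the $\sigma$-algebras $\cA_\ell=T^\ell\cA$ increase to the Borel $\sigma$-algebra modulo null sets.
\item The measure $J$ projects to $\hat m$ and is $\iota$-invariant. Each $\cA$-measurable function has the same value at $z$ and $\exp(w)z$ for $J$-a.e.\ $(z,w)$.
\item Let $D(z)$ be the linear span of the support of the conditional law of $w$ given $\cA$. Then $D\ne0$ with positive probability, and almost everywhere
\[
g_0D(z)\subset D(Tz),\qquad\norm{\alpha_n|_{D(z)}}\to0.
\]
\end{enumerate}
\end{prop}

\subsection{Positive entropy}
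Fix a compact set $K\subset X$ with $\nu(K)>0$. Choose $r>0$ such that for all $x\in K$, the map $u\mapsto\exp(u)x$ is a diffeomorphism from $\{\abs{u}<r\}$ onto an open set. Let $\hat K=\Omega\times K$. For $z\in\hat K$ with first return time $\tau$, put $\chi_K(z)=\sum_{0\le j<\tau}\chi(g_j)$. This function is integrable by Kac's formula. So is $\chi_K^-(z)$, the value of $\chi_K$ at the previous visit to $\hat K$.

For $k\ge1$ define a countable partition $\cP^k$ of $\hat Z$ as follows. The complement of $\hat K$ is one cell. For each integer $i\ge0$, cut $\{z\in\hat K:\lceil\chi_K(z)\rceil=i\}$ according to the $X$-coordinate into $O_k(e^{i\dim G})$ cells, so that any two $X$-coordinates in a cell differ by some $\exp(u)$ with $\abs{u}<re^{-i}/k$. Since $\chi_K$ is integrable, $\cP^k$ has finite entropy.

For a partition $\cP$ and a set $I\subset\Z$, write $\cP_I=\bigvee_{j\in I}T^{-j}\cP$. All entropies are conditional on $\cF$, which we suppress from the notation. For $\cP$ of finite entropy, let
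\[
\mathrm h(\cP)=\lim_{n\to\infty}\tfrac1n\Ent(\cP_{[0,n)})=\Ent(\cP\mid\cP_{[1,\infty)}).
\]

Suppose that $(\omega,x)$ and $(\omega,y)$ lie in the same cell of $\cP^k_I$, where $I\subset[0,\infty)$ is an interval, and that they visit $\hat K$ at a time $s\in I$. Then there is $u\in\fg$ with
\begin{equation}\label{eq;shadow}
y=\exp(u)x\quad\text{and}\quad\abs{\alpha_ju}<r/k\ \text{ for all }j\in I,\ j\ge s.
\end{equation}
Indeed, the displacement at time $s$ is so small that it stays below $r/k$ up to and including the next visit. By the choice of $r$ it then coincides with the displacement provided by the cell at that visit, and we can iterate.

\begin{lem}\label{lem;entropy}
We have $\mathrm h(\cP^1)>0$.
\end{lem}

\begin{proof}
For $z=(\omega,x)\in\hat K$, consider the open set
\[
U_n(z)=\{\exp(u)x:\abs{u}<r,\ \abs{\alpha_nu}<r\}.
\]
Let $Y_n$ be the set of $z\in\hat K$ such that, for every $j\ge0$, the word $(g_{-j},\dots,g_{n-1})$ is tame, and $\chi_K^-(T^{-j}z)\le c(j+n)$ whenever $T^{-j}z\in\hat K$. By the ergodic theorem, $\hat m(Y_n)\to\nu(K)$. We claim that
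\begin{equation}\label{eq;collision}
\int_{Y_n}\nu_b(U_n(z))\dd\hat m(z)\le Ce^{-c'n}.
\end{equation}
By \eqref{eq;shadow}, the cell of $\cP^1_{[0,n]}$ through $z\in\hat K$ has conditional measure at most $\nu_b(U_n(z))$ given $\cF$. By the claim and Markov's inequality, this is at most $e^{-c'n/2}$ on a set of measure $\nu(K)-o(1)$. So the claim gives $\mathrm h(\cP^1)\ge c'\nu(K)/2$.

To prove it, fix $n$ and take $N$ large. Let $x_j$ be the $X$-coordinate of $T^jz$. Choose $y_{-N}$ of law $\nu$ independently of $z$, and put $y_{j+1}=g_jy_j$. Given $z$, the law of $y_0$ is $(b_1\dotsm b_N)_*\nu$, which tends to $\nu_b$. As $U_n(z)$ is open, Fatou's lemma reduces us to bounding
\[
\limsup_{N\to\infty}\PP\bigl(z\in Y_n,\ y_0\in U_n(z)\bigr).
\]

On this event write $y_0=\exp(u_0)x_0$ as in the definition of $U_n(z)$. Define $u_j$ for all $j\in\Z$ by $u_{j+1}=g_ju_j$, and let $v_j$ be its $\fv$-component. Let $j\in[0,N]$ be maximal with $x_{-j}\in K$ and $\abs{u_{-j}}<r$. Then $u_{-j}$ is the unique vector of norm less than $r$ leading from $x_{-j}$ to $y_{-j}$. For each fixed $j$, the pair $(x_{-j},y_{-j})$ is independent of $g_{-j},g_{-j+1},\dots$ There are two cases.

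Suppose that the trajectory of $x$ visits $K$ during $[-N,-j)$. At the last such visit the displacement has norm at least $r$. Its $\fl$-component is constant in time and of norm less than $r$, so its $\fv$-component has norm at least $r$. Since $z\in Y_n$, it follows that
\[
\abs{v_{-j}}\ge re^{-c(j+n)}>e^{-c(j+n)}\abs{v_n}.
\]
The word carrying $v_{-j}$ to $v_n$ is tame. By Lemma~\ref{lem;tame}, this case has probability at most $\sum_{j\ge0}Ce^{-c'(j+n)}$.

Otherwise $-j$ is the first visit to $K$ from time $-N$ on. This is a stopping time for the process started at time $-N$, and the law of that process does not depend on $N$. Since $L$-orbits are $\nu$-null, almost surely $y_{-N}\notin Lx_{-N}$. So the small displacement at the first visit, if there is one, has nonzero $\fv$-component, and its subsequent images almost surely tend to infinity. The probability that its image has norm less than $r$ at time $N+n$ after the start thus tends to $0$ as $N\to\infty$. This proves \eqref{eq;collision}.
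\end{proof}

\subsection{Asymptotic pairs}
We need the following form of Pinsker's lemma.

\begin{lem}\label{lem;pinsker}
Let $\cP,\cR,\cQ$ be partitions of finite entropy, with $\cR$ refining $\cP$. Then
$\Ent(\cP\mid\cR_{[1,\infty)}\vee\cQ_{[k,\infty)})\to\Ent(\cP\mid\cR_{[1,\infty)})$ as $k\to\infty$.
\end{lem}

\begin{proof}
By the chain rule, the difference of the two sides is largest for $\cP=\cR$, so we assume this. With $\cS=\cR\vee\cQ$,
\begin{align*}
\sum_{k=1}^n\Ent(\cR\mid\cR_{[1,\infty)}\vee\cQ_{[k,\infty)})
&=\Ent(\cR_{[0,n)}\mid\cS_{[n,\infty)})\\
&\ge\Ent(\cS_{[0,n)}\mid\cS_{[n,\infty)})-\Ent(\cS_{[0,n)}\mid\cR_{[0,n)})\\
&=n\mathrm h(\cS)-n\bigl(\mathrm h(\cS)-\mathrm h(\cR)\bigr)+o(n).
\end{align*}
The summands increase with $k$ and are at most $\mathrm h(\cR)$, so they converge to it.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop;pairs}}]
Put $n_1=1$. Applying Lemma~\ref{lem;pinsker} with $\cR=\bigvee_{i\le k}T^{-(n_i-1)}\cP^i$ and $\cQ=\cP^{k+1}$, choose $n_2,n_3,\dots\geq1$ successively so that
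\[
\Ent\Bigl(\cP^1\Bigm|\bigvee_{i\le k}\cP^i_{[n_i,\infty)}\Bigr)>\mathrm h(\cP^1)/2\qquad\text{for all }k.
\]
Let $\cA=\cF\vee\bigvee_{i\geq1}\cP^i_{[n_i,\infty)}$. By martingale convergence, $\Ent(\cP^1\mid\cA)>0$. Property~(i) holds because $\cF$ and the partitions $T^{-j}\cP^i$, $j\in\Z$, $i\geq 1$, separate the points whose orbits visit $\hat K$.

Let $z,z'$ have law $\hat m$ and be conditionally independent copies given $\cA$. They have the same $\omega$ and lie in the same cell of each $\cP^i_{[n_i,\infty)}$, and $z\ne z'$ with positive probability. By \eqref{eq;shadow} we have $z'=\exp(w)z$ for a vector $w$ with $\alpha_nw\to0$. Here we use that the vectors obtained for different $i$ agree, as is seen at a late visit to $\hat K$. For the same reason $w$ is unique, so exchanging $z$ and $z'$ replaces $w$ by $-w$. Clearly $w\in\fv$.

Let $J^0$ be the law of $(z,w)$. With $T(z,w)=(Tz,g_0w)$, set
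\[
J=\sum_{k\ge0}2^{-k-1}\,T^k_*J^0.
\]
Each $T^k_*J^0$ satisfies (ii), since $T^{-k}\cA\subset\cA$. Hence so does $J$.

The field $D$ is the smallest $\cA$-measurable field of subspaces containing $w$ for $J$-a.e.\ $(z,w)$. It is not almost everywhere zero. One such field is $\{u\in\fv:\alpha_nu\to0\}$, so $\norm{\alpha_n|_{D(z)}}\to0$. Another is $g_0^{-1}D(Tz)$, because $T_*J\le2J$ and $T^{-1}\cA\subset\cA$. This proves (iii).
\end{proof}

\section{Unipotent invariance}\label{sec;drift}

This section contains the proof of Theorem~\ref{thm;unipotent}. We work on
\[
\Xi=Z\times\fvx,\qquad g(b,x,v)=(gb,gx,gv).
\]
These maps commute with $\iota$. For a point $\xi$ of $Z$ or $\Xi$, we write $\beta_t\xi$ for the result of applying $h_1,\dots,h_t$ in turn.

\subsection{Separating a pair}\label{sec;separation}
Let $(z,w)$ have law $J$, independently of $h$. Follow the pair for $\ell$ steps along $\omega$ and then for $t$ steps along $h$. This gives the random point
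\[
\xi_{\ell,t}=\beta_t\bigl((T^\ell z)^-,\alpha_\ell w\bigr),\qquad\text{with displacement}\quad v_{\ell,t}=\beta_t\alpha_\ell w.
\]
We need the moment at which the pair separates to be typical for both points. This is the role of part~(iii) of the next lemma.

\begin{lem}\label{lem;clock}
There are $R>1$, $p>0$, integers $\kappa,k_0\geq1$ and events $E_{\ell,t}$, depending on $(z,w,h)$, such that:
\begin{enumerate}
\item $E_{\ell,t}$ is unchanged when $(z,w)$ is replaced by $\iota(z,w)$, and $1\le\abs{v_{\ell,t}}\le R$ on $E_{\ell,t}$;
\item $\sum_{t<\kappa N}\PP(E_{\ell,t})\ge p$ whenever $N$ is large and $N\le\ell<2N$;
\item for every $t$ and every measurable $f\ge0$ on $\hat Z\times H^\N$,
\[
\sum_{\ell\ge0}\EE\bigl[\one_{E_{\ell,t}}f(T^\ell z,h)\bigr]\le k_0\,\EE f(z,h).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $d=\dim\fv$. Given $\cA$, draw $w^1,\dots,w^d$ independently from the conditional law of $w$. With positive probability they span $D(z)\ne0$. By Egorov's theorem we can find an $\cA$-measurable set $Y$ on which $\norm{\alpha_n|_{D(z)}}\to0$ uniformly, and a constant $R_1\geq1$, such that the following event has probability $p_0>0$:
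\begin{equation}\label{eq;frame}
\begin{gathered}
z\in Y,\qquad 1/R_1\le\max_i\abs{w^i}\le R_1,\\
\norm{S|_{D(z)}}\le R_1\max_i\abs{Sw^i}\quad\text{for all linear maps }S\colon\fv\to\fv.
\end{gathered}
\end{equation}
Let $R_2>1$ be so large that the probability in Lemma~\ref{lem;renewal}(iv) is at most $1/(4d)$ for the bound $R_2$. Put $R=R_1R_2$ and
\[
E_{\ell,t}=\bigl\{z\in Y,\quad 1\le\abs{v_{\ell,t}}\le R,\quad 1/R\le\norm{\beta_t\alpha_\ell|_{D(z)}}\le R\bigr\}.
\]
Then (i) follows from Proposition~\ref{prop;pairs}(ii).

For (ii), choose $\kappa$ with $c\kappa>3\kappa_0$ and condition on \eqref{eq;frame}. With probability tending to $1$ as $N\to\infty$, uniformly in $\ell\in[N,2N)$, we have
\[
e^{-3\kappa_0N}\le\max_i\abs{\alpha_\ell w^i}\le1.
\]
Let $t$ be the first time at which $\max_i\abs{\beta_t\alpha_\ell w^i}>1$. By Lemma~\ref{lem;renewal}(i) and (iv), for large $N$ there is probability at least $1/2$ that $t<\kappa N$ and that this maximum is at most $R_2$. In that case \eqref{eq;frame} shows that $E_{\ell,t}$ holds with a maximizing $w^i$ in place of $w$. By symmetry in $i$, we get (ii) with $p=p_0/(2d)$.

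For (iii), choose $k_0$ such that $\norm{\alpha_n|_{D(z)}}<R^{-2}$ for $z\in Y$ and $n\ge k_0$. Drop the condition on $v_{\ell,t}$ from $E_{\ell,t}$ and use the $T$-invariance of $\hat m$. It remains to see that, for fixed $z,h,t$, at most $k_0$ values of $\ell$ satisfy
\[
T^{-\ell}z\in Y\quad\text{and}\quad a_\ell\coloneqq\norm{\beta_tg_{-1}\dotsm g_{-\ell}|_{D(T^{-\ell}z)}}\in[1/R,R].
\]
If two such values satisfied $\ell'\ge\ell+k_0$, the equivariance of $D$ would give $a_{\ell'}<R^{-2}a_\ell$, which is impossible.
\end{proof}

\subsection{A stationary measure on pairs}\label{sec;M}
Write $\Law(\xi;E)$ for the law of $\xi$ restricted to the event $E$. Define measures $M_N'\le M_N$ on $\Xi$ by
\begin{align*}
M_N&=\frac1N\sum_{N\le\ell<2N}\ \sum_{t\ge0}\Law(\xi_{\ell,t};w\ne0),\\
M_N'&=\frac1N\sum_{N\le\ell<2N}\ \sum_{t<\kappa N}\Law(\xi_{\ell,t};E_{\ell,t}).
\end{align*}
By Lemma~\ref{lem;clock}, $M_N'$ is $\iota$-invariant, is carried by $\{1\le\abs{v}\le R\}$, and has mass at least $p$ for large $N$. Its projection to $Z$ is at most $k_0\kappa\,m$. In particular the sequence is tight. Along a subsequence it converges weakly to a measure $M'$ with the same four properties.

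The map $H\times\Xi\to\Xi$, $(g,\xi)\mapsto g\xi$, is a Borel bijection. Its inverse is $\xi\mapsto(b_1,\pi\xi)$, where
\[
\pi(b,x,v)=\bigl((b_2,b_3,\dots),b_1^{-1}x,b_1^{-1}v\bigr).
\]
We also write $\pi$ for the analogous $m$-preserving map of $Z$. If $\tilde M$ is a $\sigma$-finite stationary measure on $\Xi$ and $0\le\varphi\le1$, then $\mu*(\varphi\tilde M)=(\varphi\circ\pi)\tilde M$. Therefore
\begin{equation}\label{eq;density}
\varphi\tilde M\text{ is stationary}\iff\varphi\circ\pi=\varphi\quad\tilde M\text{-a.e.}
\end{equation}

\begin{prop}\label{prop;M}
There is a stationary measure $M\ge M'$ on $\Xi$ such that:
\begin{enumerate}
\item $M(Z\times A)\le C$ for all shells $A$, and $M(Y\times\fvx)=0$ whenever $m(Y)=0$;
\item for every annulus $A$ and every $\delta>0$,
\[
M\bigl(\{v\in A,\ \abs{(b_1\dotsm b_k)^{-1}v}>\delta\}\bigr)\to0\quad\text{as }k\to\infty;
\]
\item $M$ is $\iota$-invariant, and it is the only stationary measure between $M'$ and $M$.
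\end{enumerate}
\end{prop}

\begin{proof}
Embed $Z$ in the compact space $\bar Z=(H\cup\{\infty\})^\N\times(X\cup\{\infty\})$. Each map $g$ extends continuously to $\bar Z$. By Lemma~\ref{lem;renewal}(ii), we have $M_N(Z\times A)\le C$ for all shells $A$. So, along a further subsequence, $M_N$ converges vaguely to a Radon measure $M_\infty\ge M'$ on $\bar Z\times\fvx$, again with bounded mass on shells.

The difference $M_N-\mu*M_N$ consists of the terms with $t=0$. It tends vaguely to zero, because $\alpha_\ell w\to0$. For $f\in C_c(\bar Z\times\fvx)$, the bound on shells gives $\abs{M_N(f\circ g)}\le C_f(1+\chi(g))$. By dominated convergence, $M_\infty$ is stationary.

Next we bound the $M_N$-measure of the set in (ii). For fixed $k$, the terms with $t<k$ contribute $o(1)$ as $N\to\infty$. The others count, for each $\ell$, the times $t\geq k$ with $v_{\ell,t}\in A$ and $\abs{v_{\ell,t-k}}>\delta$. Each such time comes at least $k$ steps after the first time at which $\abs{v_{\ell,\cdot}}>\delta$. Their expected number is thus at most $\eps_A(\delta,k)$. Since we may enlarge $A$ and pass to its interior, Lemma~\ref{lem;renewal}(iii) shows that (ii) holds for the restriction of $M_\infty$ to $\Xi$.

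Write $M_\infty=M_1+M_2$, where $M_1$ vanishes over $m$-null subsets of $\bar Z$ and $M_2$ lies over such a set. Convolution with $\mu$ preserves both properties, since $H\times\bar Z\to\bar Z$ is injective and sends $\mu\otimes m$ to $m$. By uniqueness of this decomposition, $M_1$ is stationary. It is carried by $\Xi$, dominates $M'$, and satisfies (i) and (ii).

Finally, let $\tilde M=M_1+\iota_*M_1$. Consider the functions $0\le\varphi\le1$ with $\varphi\circ\pi=\varphi$ almost everywhere and $\varphi\tilde M\ge M'$. This class is closed under countable infima, so it contains its essential infimum $\varphi_0$. By \eqref{eq;density}, $M=\varphi_0\tilde M$ is the least stationary measure between $M'$ and $\tilde M$. In particular $M\le M_1$, which gives (i) and (ii). Since $M'$ and $\tilde M$ are $\iota$-invariant, so is $M$.
\end{proof}

By (i) we can write
\[
M=\int_Z\delta_z\otimes F(z)\dd m(z),
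\]
where each $F(z)$ is a Radon measure on $\fvx$. Because $(g,z)\mapsto gz$ is a bijection, stationarity of $M$ means that
\begin{equation}\label{eq;equivariance}
F(gz)=g_*F(z)\qquad\text{for }\mu\otimes m\text{-a.e.\ }(g,z).
\end{equation}

\subsection{Changing the future}\label{sec;futures}
The $\sigma$-algebra $\cA_\ell$ was built from the trajectory $\omega$. We now show that it nevertheless almost determines the values of $F$ along the independent trajectory $h$. Here $z$ has law $\hat m$.

\begin{prop}\label{prop;futures}
Let $\psi\in C_c(\fvx)$, and let $\Phi\in L^1(m)$ be the integral of $\psi$ against $F$. For every $\eps>0$ there is $\ell$ such that, for all large $N$, there are functions $\Psi_t(z,h)$, $t<N$, which are $\cA_\ell$-measurable in $z$ and satisfy
\[
\frac1N\sum_{t<N}\EE\bigl|\Phi(\beta_tz^-)-\Psi_t(z,h)\bigr|\le\eps.
\]
\end{prop}

\begin{proof}
\textsc{Cutting $F$ along $\omega$.} For $z=(\omega,x)$, let $\rho_z$ be the restriction of $F(z^-)$ to
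\[
V(\omega)=\{u\in\fvx:\abs{u}\le1<\abs{\alpha_ju}\text{ for all }j\ge1\}.
\]
By Proposition~\ref{prop;M}(i),
\[
\EE\rho_z(\fvx)\le\int_{\{\abs{u}\le1\}}\mu\bigl(\{g:\abs{gu}>1\}\bigr)\dd M\le C\sum_{j\ge0}\mu(\chi>j)<\infty.
\]
We have $\alpha_nu\in V(\sigma^n\omega)$ exactly when $n$ is the last time with $\abs{\alpha_nu}\le1$. Fix an integer $\kappa_1$ with $c\kappa_1>\kappa_0$. By \eqref{eq;equivariance},
\begin{equation}\label{eq;cut}
\Phi(\beta_tz^-)=F(z^-)(\psi\circ\beta_t)=\sum_{0\le n<\kappa_1N}\rho_{T^nz}(\psi\circ\beta_t\alpha_n^{-1})+r_t.
\end{equation}
The remainder $r_t$ is the integral of $\psi\circ\beta_t$ against $F(z^-)$ over those $u$ that have no such last time in $[0,\kappa_1N)$.

\textsc{The remainder.} Let $p_N(u)$ be the probability, over $(g_j)_{j\geq0}$, that $u$ has no such last time. Let $A$ be an annulus containing $\supp\psi$. Independence and the stationarity of $M$ give
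\[
\EE\abs{r_t}\le\norm{\psi}_\infty\int_{Z\times A}p_N\bigl((b_1\dotsm b_t)^{-1}v\bigr)\dd M(b,x,v).
\]
By Lemma~\ref{lem;renewal}(i), $p_N\to0$ uniformly on $\{e^{-\kappa_0N}\le\abs{u}\le1\}$. Moreover,
\[
e^{-\kappa_0t}\le\abs{(b_1\dotsm b_t)^{-1}v}\le1
\]
outside a subset of $Z\times A$ whose $M$-measure tends to $0$ as $t\to\infty$. The upper bound is Proposition~\ref{prop;M}(ii), and the lower bound is the law of large numbers for $\chi(b_i)$. It follows that $\frac1N\sum_{t<N}\EE\abs{r_t}\to0$.

\textsc{The main terms.} Let $\rho^\ell$ be the conditional expectation of the random measure $\rho$ given $\cA_\ell$. Define
\[
\Psi_t(z,h)=\sum_{0\le n<\kappa_1N}\rho^\ell_{T^nz}(\psi\circ\beta_t\alpha_n^{-1}).
\]
This is $\cA_\ell$-measurable in $z$, since $\cF\subset T^{-n}\cA_\ell\subset\cA_\ell$.

For almost every $\omega$, the measures $\rho_{(\omega,x)}$ and $\rho^\ell_{(\omega,x)}$ have the same finite mean $\bar\rho_\omega$ with respect to $\nu_b$. Hence
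\[
q_\ell^\omega(f)=\int_X\bigl|\rho_{(\omega,x)}(f)-\rho^\ell_{(\omega,x)}(f)\bigr|\dd\nu_b(x)
\]
is a seminorm on $L^1(\bar\rho_\omega)$ bounded by $2\norm{f}_1$. For each non-negative $f\in C_c(\fvx)$, martingale convergence and Scheff\'e's lemma give $q_\ell^\omega(f)\to0$ for almost every $\omega$. By separability and density, for almost every $\omega$ this holds for all $f\in L^1(\bar\rho_\omega)$.

Let $e_\ell(\omega)$ be the corresponding quantity of Lemma~\ref{lem;approx}. It is measurable, since by Fatou's lemma the supremum defining it can be taken over a countable dense set. That lemma and dominated convergence give $\int e_\ell\dd\mu^\Z\to0$.

Now fix $n$ and condition on $\omega$. The $X$-coordinate of $T^nz$ is then distributed according to the limit measure attached to $\sigma^n\omega$, and $\alpha_n^{-1}$ is a fixed linear map. Therefore
\[
\sum_{t\ge0}\EE\bigl|(\rho_{T^nz}-\rho^\ell_{T^nz})(\psi\circ\beta_t\alpha_n^{-1})\bigr|\le\int e_\ell\dd\mu^\Z.
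\]
Summing over $n$ and using \eqref{eq;cut}, the average in the statement is at most $\kappa_1\int e_\ell\dd\mu^\Z+o(1)$ as $N\to\infty$.
\end{proof}

\subsection{From symmetry to invariance}\label{sec;proof_unip}

\begin{prop}\label{prop;equal}
We have $F(\exp(v)z)=F(z)$ for $M$-a.e.\ $(z,v)\in\Xi$.
\end{prop}

\begin{proof}
Take $\psi,\Phi,\eps$ as in Proposition~\ref{prop;futures}, and apply it with $\kappa N$ in place of $N$. Let $\ell_0$ be the index it provides. For $\ell\ge N\ge\ell_0$, the function $\Psi_t(T^\ell\,\cdot\,,h)$ is $\cA$-measurable. It therefore has the same value at the two points of a $J$-typical pair. By the triangle inequality and Lemma~\ref{lem;clock}(i) and (iii), for large $N$ we get
\begin{align*}
&\int\abs{\Phi(z)-\Phi(\exp(v)z)}\dd M_N'(z,v)\\
&\qquad\le\frac2N\sum_{t<\kappa N}\sum_{\ell}\EE\Bigl[\one_{E_{\ell,t}}\bigl|\Phi(\beta_t(T^\ell z)^-)-\Psi_t(T^\ell z,h)\bigr|\Bigr]\le2k_0\kappa\eps.
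\end{align*}
Under $M_N'$ and under $M'$, the laws of both $z$ and $\exp(v)z$ are at most $k_0\kappa\,m$. Approximating $\Phi$ in $L^1(m)$ by bounded continuous functions, we may thus pass to the limit on the left. Letting $\eps\to0$ and using countably many $\psi$, we find that $M'$ is carried by
\[
\Xi_0=\{(z,v):F(\exp(v)z)=F(z)\}.
\]
Since $M$ is $\iota$-invariant, \eqref{eq;equivariance} applies $\mu\otimes M$-almost everywhere both at $z$ and at $\exp(v)z$. So $\Xi_0$ is $\pi$-invariant modulo $M$. By \eqref{eq;density}, $M|_{\Xi_0}$ is a stationary measure between $M'$ and $M$, and hence equals $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm;unipotent}}]
Let $\eta$ be the law of $F$ under $m$. For a Radon measure $\phi$ on $\fvx$, let $\lambda_\phi$ be the conditional law of the $X$-coordinate given $F=\phi$. Then $\nu=\int\lambda_\phi\dd\eta(\phi)$. The image of $M$ under $(b,x,v)\mapsto(F(b,x),x,v)$ is
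\[
\int\delta_\phi\otimes\lambda_\phi\otimes\phi\dd\eta(\phi).
\]
By Proposition~\ref{prop;equal} and the symmetry of $M$, it is invariant under $(\phi,x,v)\mapsto(\phi,\exp(v)x,-v)$. So for $\eta$-a.e.\ $\phi$, the product $\lambda_\phi\otimes\phi$ is invariant under $(x,v)\mapsto(\exp(v)x,-v)$. Disintegrating over $v$, we see that $\exp(v)$ preserves $\lambda_\phi$ for $\phi$-a.e.\ $v$. Since stabilizers are closed,
\begin{equation}\label{eq;invariance}
\exp(v)_*\lambda_\phi=\lambda_\phi\qquad\text{for all }v\in\supp\phi.
\end{equation}

By Proposition~\ref{prop;M}(ii) there is a sequence $k_i\to\infty$ such that $(b_1\dotsm b_{k_i})^{-1}v\to0$ for $M$-a.e.\ $(b,x,v)$. This has two consequences. First, conjugation does not change the spectrum of $\ad v$. So for $\eta$-a.e.\ $\phi$, the support of $\phi$ consists of $\ad$-nilpotent vectors.

Second, let $s(z)\in[0,\infty]$ be the distance from $0$ to $\supp F(z)$. By \eqref{eq;equivariance}, $F(\pi^kz)$ is the image of $F(z)$ under $(b_1\dotsm b_k)^{-1}$. Hence $s(\pi^{k_i}z)\to0$ almost everywhere on the set $\{F\ne0\}$, which has positive measure because $M\ne0$. Since $\pi$ preserves $m$, it follows that $s=0$ on a set of positive measure.

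Thus, for a set of $\phi$ of positive $\eta$-measure, there are $\ad$-nilpotent vectors $v_n\to0$ in $\supp\phi$. Let $u$ be a limit point of $v_n/\abs{v_n}$. It is nonzero and $\ad$-nilpotent. Every element of $\exp(\R u)$ is a limit of powers of the elements $\exp(v_n)$, and so preserves $\lambda_\phi$ by \eqref{eq;invariance}.
\end{proof}

\section{Measure rigidity}\label{sec;rigidity}

It remains to derive Theorem~\ref{thm;rigidity}. We first treat the two alternatives for $\nu$ and then induct on $\dim G$. In \S\S\ref{sec;centralizer}--\ref{sec;ratner}, $G$ is connected and $\nu$ is an ergodic stationary probability measure on $X$.

\subsection{Measures charging an orbit of the centralizer}\label{sec;centralizer}

\begin{lem}\label{lem;centralizer}
If some $L$-orbit has positive measure, then $\nu$ is $\Gamma_\mu$-invariant and homogeneous.
\end{lem}

\begin{proof}
Call $y$ generic if $\frac1n\sum_{k<n}\mu^{*k}*\delta_y\to\nu$. By the ergodic theorem, almost every point is generic. If $l\in L$ and both $y$ and $ly$ are generic, then $l_*\nu=\nu$, because $l$ commutes with $H$. So the generic points of an $L$-orbit lie in one orbit of $L_0=L\cap\Stab_G(\nu)$. In particular, some $L_0$-orbit has positive measure.

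Let $\cO$ be the finite set of $L_0$-orbits of maximal measure, and let $\Gamma$ be the group of $g\in H$ that permute $\cO$. For $O\in\cO$ we have $\nu(O)=\int\nu(g^{-1}O)\dd\mu(g)$, so $\mu(\Gamma)=1$. By ergodicity, $\Gamma$ is transitive on $\cO$ and $\nu$ is carried by $\bigcup\cO$. For $g\in\Gamma$, the measure $g_*\nu$ is $L_0$-invariant and gives each $O\in\cO$ the same mass as $\nu$. An orbit carries at most one invariant probability measure, so $g_*\nu=\nu$. The closed group $\Stab_G(\nu)$ therefore contains the image of $\Gamma_\mu$ and acts transitively on $\bigcup\cO$.
\end{proof}

\subsection{Decomposition into homogeneous measures}\label{sec;ratner}
We quote two results on unipotent flows, both valid for any discrete subgroup $\Lambda$ of a connected Lie group $G$. Let $\cE$ be the set of probability measures on $X$ that are invariant and ergodic under some non-trivial $\Ad$-unipotent one-parameter subgroup.

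\begin{thm}[Ratner~{\cite[Theorems~1 and~1.1]{ratner}}]\label{thm;ratner}
Each $\lambda\in\cE$ is carried by a single closed orbit of $\Stab_G(\lambda)^\circ$. The set $\cE$ is a countable union of $G$-orbits.
\end{thm}

\begin{thm}[Mozes--Shah~{\cite[Theorem~1.1, Corollary~1.1]{ms}}]\label{thm;ms}
If a sequence in $\cE$ converges weakly to a probability measure, then the limit is invariant and ergodic under an $\Ad$-unipotent one-parameter subgroup.
\end{thm}

Let $\cU$ be the set of probability measures invariant under some non-trivial $\Ad$-unipotent one-parameter subgroup. It is closed, since the $\ad$-nilpotent unit vectors form a compact set. It contains no Dirac mass, since $\Lambda$ is discrete. So Theorem~\ref{thm;ms} implies that $\cE$ is closed in the space of probability measures.

\begin{lem}\label{lem;decomposition}
If all $L$-orbits are $\nu$-null, then there is $\lambda\in\cE$ and, with $S=\Stab_G(\lambda)$, an ergodic stationary probability measure $\eta$ on $G/S$ such that
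\begin{equation}\label{eq;decomposition}
\nu=\int_{G/S}g_*\lambda\dd\eta(gS).
\end{equation}
\end{lem}

\begin{proof}
By Markov's inequality and Prokhorov's theorem, a family of probability measures on $\cE$ is tight as soon as its barycenters are. Hence the convex set $\cC$ of all barycenters is closed. By ergodic decomposition it contains $\cU$, and therefore all averages of elements of $\cU$.

Theorem~\ref{thm;unipotent} thus provides a probability measure $\eta_0$ on $\cE$ whose barycenter is at most $C\nu$. The barycenters of $\frac1n\sum_{k<n}\mu^{*k}*\eta_0$ obey the same bound. So these measures have a limit point $\eta$, which is a stationary probability measure on $\cE$. Its barycenter is stationary and at most $C\nu$, hence equal to $\nu$ by ergodicity. For the same reason, almost every ergodic component of $\eta$ has barycenter $\nu$. By the countability in Theorem~\ref{thm;ratner}, such a component is carried by a single $G$-orbit.
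\end{proof}

\subsection{Conclusion of the proof}
We shall use two observations. First, let $\lambda$ be homogeneous with stabilizer $S$, let $k=\dim S$, and let $\mathbf p\in\bigwedge^k\fg$ span $\bigwedge^k\Lie(S)$. As $S$ contains a lattice, it is unimodular, and so $S\mathbf p\subset\{\pm\mathbf p\}$. Second, if a vector $\mathbf p$ in a representation of $H$ is not $H$-fixed, then $\abs{\beta_t\mathbf p}\to\infty$ almost surely. This follows from $H$-expansion and complete reducibility.

\begin{proof}[Proof of Theorem~\textup{\ref{thm;rigidity}}]
We prove invariance and homogeneity by induction on $\dim G$, for all continuous homomorphisms $H\to G$. The $G^\circ$-orbits in $X$ are countable in number and $H$-invariant, so one of them carries $\nu$. We may therefore assume that $G$ is connected. If an $L$-orbit has positive measure, which is always so when $\dim G=0$, then Lemma~\ref{lem;centralizer} applies.

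Otherwise take $\lambda,S,\eta$ from Lemma~\ref{lem;decomposition}, and $\mathbf p$ as above. Note that $k=\dim S>0$. The map $gS\mapsto\pm g\mathbf p$ sends $\eta$ to an ergodic stationary probability measure on $(\bigwedge^k\fg)/\{\pm1\}$. By the second observation, this measure vanishes on every compact set of non-fixed vectors. It is therefore carried by the $H$-fixed vectors, and by ergodicity it is a Dirac mass. After replacing $\lambda$ by a translate, we may assume that it sits at $\pm\mathbf p$.

The closed subgroup $G_1=\{g\in G:g\mathbf p=\pm\mathbf p\}$ then contains $S$ and the image of $H$, and it normalizes $S^\circ$. The measure $\eta$ is carried by
\[
G_1/S\cong(G_1/S^\circ)\big/(S/S^\circ).
\]
This is the quotient of a Lie group of dimension less than $\dim G$ by a discrete subgroup. By induction, $\eta$ is $\Gamma_\mu$-invariant and is carried by one orbit $S_1gS/S$, where $g\in G_1$ and $S_1\supset S^\circ$ is the stabilizer of $\eta$ in $G_1$. By \eqref{eq;decomposition}, $\nu$ is invariant under $\Gamma_\mu$ and under $S_1$. If $S^\circ x$ is the orbit carrying $\lambda$, then $Sx=S^\circ x$, and $\nu$ is carried by
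\[
S_1gS^\circ x=S_1S^\circ gx=S_1gx.
\]
So $\nu$ is homogeneous, and the induction is complete.

Finally, let $\mathbf p$ span the top exterior power of $\Lie(\Stab_G(\nu))$. Since $\Gamma_\mu$ preserves $\nu$, the first observation gives $\beta_t\mathbf p=\pm\mathbf p$ almost surely. By the second, $\mathbf p$ is $H$-fixed. Hence $H$ normalizes $\Stab_G(\nu)^\circ$.
\end{proof}

\end{document}
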